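\documentclass[11pt]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\usepackage[margin=1.1in]{geometry}

\newtheorem{thm}{Theorem}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\Pc}{\mathcal{P}}
\newcommand{\1}{\mathbf{1}}
\newcommand{\ep}{\varepsilon}
\newcommand{\Law}{\operatorname{Law}}
\newcommand{\sm}{\setminus}

\begin{document}
\title[A Pr\'ekopa-Leindler inequality for matroids]{A Pr\'ekopa-Leindler inequality for matroids and strongly log-concave measures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that entropy is displacement convex, with positive curvature, relative to every strongly log-concave measure on the $r$-subsets of a finite set. This yields curved Pr\'ekopa-Leindler, Four Functions and Brunn-Minkowski inequalities on the bases of any matroid. A version with a dimension-free curvature term characterizes strong log-concavity, in analogy with Borell's theorem. As applications, the isoperimetric inequalities of Harper and of Margulis extend, up to universal constants, from the hypercube to all matroids. In particular the basis graph of a matroid of rank $r$ has vertex expansion at least $c/\sqrt r$, which is the optimal order.
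\end{abstract}

\maketitle

\section*{Introduction}
In Euclidean space, log-concave measures satisfy the Pr\'ekopa-Leindler Inequality, and no other measures do. Our purpose is to prove a discrete counterpart of this fact. We start with the classical statement \cite{Pre,Lei,Bor}.

\begin{thm}[Pr\'ekopa, Leindler, Borell]\label{thm:classical}
Let $\mu$ be a measure on $\R^n$ with a positive continuous density. This density is log-concave if and only if
\[
\Big(\int f\,d\mu\Big)^{1-t}\Big(\int g\,d\mu\Big)^t\leq \int h\,d\mu
\]
whenever $t\in(0,1)$ and $f,g,h:\R^n\to\R^+$ are measurable functions with $f(x)^{1-t}g(y)^t\leq h((1-t)x+ty)$ for all $x,y$.
\end{thm}

Behind this inequality lies McCann's displacement convexity of entropy \cite{McC}. Positive Ricci curvature improves both statements by a term quadratic in the distance \cite{CMS}, and the improved convexity is the definition of curvature used by Lott, Sturm and Villani \cite{LV,Stu}.

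Gozlan, Roberto, Samson and Tetali \cite{GRST} pointed out that the discrete notions of curvature had not produced a satisfactory Pr\'ekopa-Leindler inequality. They singled out two convincing discrete examples, the Four Functions Theorem \cite{AD} on $\{0,1\}^n$ and the Klartag-Lehec Inequality \cite{KL} on $\Z$, and derived both from a displacement convexity theorem on the integers. Halikias, Klartag and Slomka \cite{HKS} extended these two inequalities to a large family of operations on $\Z^n$. Earlier, Ollivier and Villani \cite{OV} had obtained a curved Brunn-Minkowski inequality on the hypercube, for $t=1/2$. All these results rest on a product structure. Another line of work \cite{GRST14,Leo,Sam,RS} replaces the intermediate point of a geodesic by a binomial distribution along it. It covers slices of the cube and other graphs satisfying a local criterion.

Meanwhile a theory of discrete log-concavity has grown from a different source. Let $\mu$ be a probability measure on the subsets of cardinality $r\geq1$ of a finite set $E$. It is called \emph{strongly log-concave} if its generating polynomial
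\[
g_\mu(v)=\sum_{x}\mu(x)\prod_{i\in x}v_i
\]
is log-concave on $(0,\infty)^E$. For homogeneous multiaffine polynomials this is the same as being strongly log-concave in the sense of Gurvits \cite{Gur}, completely log-concave \cite{AOV} or Lorentzian \cite{BH}. The class contains:
\begin{itemize}
\item the product measures on $E_1\times\dots\times E_r$, with $E$ the disjoint union of the $E_k$;
\item the homogeneous strongly Rayleigh measures \cite{BBL}, such as weighted spanning trees and determinantal projection processes;
\item the uniform measure on the bases of any matroid of rank $r$ \cite{AOV,BH}.
\end{itemize}
The support $\B$ of a strongly log-concave measure is always the set of bases of a matroid. We equip it with the distance $d(x,y)=|x\sm y|$, which is the graph distance of the basis exchange graph. A \emph{geodesic} is a sequence $z_0,\dots,z_n$ in $\B$ with $d(z_k,z_l)=|k-l|$.

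The spectral gap \cite{ALOV} and the modified logarithmic Sobolev constant \cite{CGM} of these measures are well understood; see also \cite{Erc}. Their curvature is a more delicate matter: the basis exchange walk can have negative curvature in the sense of Ollivier \cite{Det}. We show that all of them are positively curved in the sense of displacement convexity. For an integer $n\geq0$ and $t\in(0,1)$, set
\[
\theta=tn-\lfloor tn\rfloor,\qquad c_t(n)=t(1-t)n^2-\theta(1-\theta).
\]
One has $c_t(n)\geq t(1-t)n(n-1)$ and $c_{1/2}(n)=\lfloor n^2/4\rfloor$.

\begin{thm}\label{thm:PL}
Let $\mu$ be strongly log-concave, $t\in(0,1)$ and $f,g,h,k:\B\to\R^+$.
\begin{itemize}
\item[$(i)$] If every geodesic $z_0,\dots,z_n$ satisfies
\[
f(z_0)^{1-t}g(z_n)^t\leq e^{c_t(n)/r}\,h(z_{\lfloor tn\rfloor})^{1-\theta}\,h(z_{\lceil tn\rceil})^{\theta},
\]
then $\left(\int f\,d\mu\right)^{1-t}\left(\int g\,d\mu\right)^t\leq\int h\,d\mu$.
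\item[$(ii)$] If every geodesic $z_0,\dots,z_n$ satisfies
\[
f(z_0)g(z_n)\leq e^{2\lfloor n^2/4\rfloor/r}\,h(z_{\lfloor n/2\rfloor})\,k(z_{\lceil n/2\rceil}),
\]
then $\int f\,d\mu\int g\,d\mu\leq\int h\,d\mu\int k\,d\mu$.
\end{itemize}
\end{thm}

Given non-empty $A,B\subset\B$, let $M_t$ be the set of the points $z_{\lfloor tn\rfloor}$ and $z_{\lceil tn\rceil}$ of geodesics from $A$ to $B$. Taking $f=\1_A$, $g=\1_B$ and a multiple of $\1_{M_t}$ for $h$ gives the Brunn-Minkowski inequality
\[
\log\mu(M_t)\geq(1-t)\log\mu(A)+t\log\mu(B)+\frac{t(1-t)}{r}\,d(A,B)\big(d(A,B)-1\big).
\]
Two antipodal points of the hypercube show that the order $1/r$ cannot be improved. To our knowledge these inequalities were not known for the spanning trees of a general graph, even without the curvature term. They follow from the convexity of entropy along optimal transport, stated as Theorem~\ref{thm:entropic} below.

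Our second result has a curvature term which does not involve $r$, and it has a converse. Write $H(\nu|\mu)=\sum\nu\log(\nu/\mu)$ for the relative entropy and $\Pc(\B)$ for the set of probability measures on $\B$. Let
\[
\alpha_t(u)=t(1-u)\log(1-u)-(1-tu)\log(1-tu),\qquad u\in[0,1].
\]
This function is convex and increasing, with $\alpha_t(u)\geq t(1-t)u^2/2$. Up to normalization it is the cost in Dembo's sharp form \cite{Dem} of Marton's transport inequality \cite{Mart} for product measures.

\begin{thm}\label{thm:Borell}
For a probability measure $\mu$ on the $r$-subsets of $E$, with support $\B$, the following are equivalent.
\begin{itemize}
\item[$(i)$] $\mu$ is strongly log-concave.
\item[$(ii)$] For all $\nu_0,\nu_1\in\Pc(\B)$ and $t\in(0,1)$ there are random elements $X\sim\nu_0$, $Y\sim\nu_1$ and $Z$ of $\B$ such that $X\cap Y\subset Z\subset X\cup Y$,
\begin{equation}\label{eq:mean}
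\P(i\in Z)=(1-t)\P(i\in X)+t\,\P(i\in Y),\qquad\forall i\in E,
\end{equation}
and
\begin{multline}\label{eq:weak}
H(\Law(Z)|\mu)\leq(1-t)H(\nu_0|\mu)+tH(\nu_1|\mu)\\
-\E\sum_{i\in X}\alpha_t\big(\P(i\notin Y|X)\big)-\E\sum_{i\in Y}\alpha_{1-t}\big(\P(i\notin X|Y)\big).
\end{multline}
\end{itemize}
\end{thm}

Theorem \ref{thm:Borell} contains Talagrand's convex distance inequality \cite{Tal95} for product measures, and extends it with the same constant (Corollary \ref{cor:Tal}).

Displacement convexity also gives isoperimetric information. For $A\subset\B$, let $A^+=\{x\in\B:d(x,A)\leq1\}$. Call $i$ \emph{pivotal} at $x\in A$ if $i\in x$ and $x\sm\{i\}$ is contained in an element of $\B\sm A$. Let $s_A(x)$ be the number of pivotal elements, with $s_A=0$ outside $A$. Then $\partial A=\{s_A>0\}$ is the inner vertex boundary of $A$.

\begin{thm}\label{thm:iso}
Let $\mu$ be strongly log-concave and $A\subset\B$. Then
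\begin{equation}\label{eq:Margulis}
\mu(\partial A)\int s_A\,d\mu\geq 2^{-12}\,\mu(A)^2(1-\mu(A))^2,
\end{equation}
and, if $0<\mu(A)\leq1/2$,
\begin{equation}\label{eq:Harper}
\mu(A^+\sm A)\geq\frac{\mu(A)}{60}\sqrt{\frac{\log(1/\mu(A))}{r}}.
\end{equation}
\end{thm}

On the hypercube these are, up to the constants, the inequalities of Margulis \cite{Marg} and of Harper \cite{Har}. Hamming balls of measure $1/2$ show that both have the right order. For matroids, Anari, Liu, Oveis Gharan and Vinzant \cite{ALOV} proved the conjecture of Mihail and Vazirani that at least $|A|$ edges leave any set $A$ of at most half of the bases. Inequality \eqref{eq:Margulis} shows that this number is at least $2^{-14}|A|^2/|\partial A|$. The vertex expansion that follows from the spectral gap is of order $1/r$, and \eqref{eq:Harper} raises it to $1/\sqrt r$. For measures under a Dobrushin condition and for slices, isoperimetric inequalities of this kind were recently obtained in \cite{CCZ} through Bakry-\'Emery curvature. These include Talagrand's stronger bound \cite{Tal93} on $\int\sqrt{s_A}\,d\mu$, which we do not reach here.

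Let us describe the method. A matroid has no coordinates along which to run the usual induction, and no monotone coupling. We join $X\sim\nu_0$ to $Y\sim\nu_1$ through a common subset $T$ and proceed in two steps.
\begin{enumerate}
\item Given $T$, we exchange the elements of $X\sm T$ for those of $Y\sm T$ one at a time. Log-concavity bounds the entropy of the intermediate basis $Z$, provided that each of its elements carries a label recording where it comes from.
\item It remains to show that little entropy is lost when the labels are erased. We choose, among optimal plans, one which makes $T$ as unpredictable as possible from $X$ and from $Y$. If the labels were too uncertain given $Z$, then cutting the trajectories at $Z$ and reconnecting them at random would produce a better plan.
\end{enumerate}
The selection of an optimal plan by an entropy criterion is in the spirit of the Schr\"odinger bridges at zero temperature of L\'eonard \cite{Leo} and Samson \cite{Sam}. Our criterion involves neither a generator nor the measure $\mu$.

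\bigskip

Here is the plan of the paper.

Section \ref{Sec1} carries out the first step.

Section \ref{Sec2} carries out the second step and proves Theorem \ref{thm:PL}.

Section \ref{Sec3} repeats the second step at positive temperature. Theorem \ref{thm:Borell} is obtained when the temperature goes to $0$.

Section \ref{Sec4} contains the proof of Theorem \ref{thm:iso}.

\section{An entropic Alexandrov-Fenchel inequality}\label{Sec1}
All random variables whose entropy we take have finitely many values. We denote by $S(\cdot)$ and $S(\cdot|\cdot)$ the Shannon entropy and its conditional version, and we set $\eta(t)=-t\log t-(1-t)\log(1-t)$. We use the duality formula
\begin{equation}\label{eq:dual}
\log\int e^\varphi\,d\mu=\max_\nu\Big\{\int\varphi\,d\nu-H(\nu|\mu)\Big\},
\end{equation}
where the maximum is attained at $\nu$ proportional to $e^\varphi\mu$. We also use Shearer's inequality: if a random set of indices $J$, independent of the random vector $\xi$, contains each index with probability $t$, then $S(\xi_J|J)\geq tS(\xi)$. Equivalently, for a product measure $\pi$, the average over $J$ of $H(\Law(\xi_J)|\pi_J)$ is at most $tH(\Law(\xi)|\pi)$.

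\subsection{Contraction of entropy}
In this section measures need not be normalized. Strong log-concavity is preserved by the \emph{tilts} $\mu(x)e^{\psi(x)}$, where $\psi\in\R^E$ and $\psi(x)=\sum_{i\in x}\psi_i$. It is also inherited by the non-zero \emph{links} $x\mapsto\mu(T\cup x)$, $x\subset E\sm T$. Indeed the generating polynomial of the link is the limit of $s^{-|T|}g_\mu$ when the variables of $T$ are set equal to $s\to\infty$.

Let $D$ be the Markov kernel which deletes a uniformly chosen element of a set. The next lemma is due to Cryan, Guo and Mousa \cite{CGM}. We include the short proof by entropic independence, taken from \cite{AJKPV}.

\begin{lem}\label{lem:CGM}
If $\mu$ is a strongly log-concave probability measure on $n$-subsets, then for every probability measure $\nu$ on its support,
\[
H(\nu D|\mu D)\leq(1-1/n)H(\nu|\mu).
\]
\end{lem}
\proof
List samples of $\nu$ and $\mu$ in uniformly random order, and let $h_k$ be the relative entropy between the laws of their first $k$ elements. Let $p$ and $q$ be the laws of the first element under $\nu$ and $\mu$, and put $v=p/q$ on the support of $q$. The tangent inequality for $\log g_\mu$ at $(1,\dots,1)$ gives $\log g_\mu(v)\leq n\sum_iq_i(v_i-1)=0$. Hence, by \eqref{eq:dual}, $h_n\geq n\sum_ip_i\log v_i=nh_1$. The same bound in the links gives $h_n-h_k\geq(n-k)(h_{k+1}-h_k)$. So $(h_n-h_k)/(n-k)$ is non-decreasing in $k$, and $h_n-h_{n-1}\geq h_n/n$.
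\endproof

\subsection{Exchanging the elements one at a time}
For a list $a=(a_1,\dots,a_n)$ we write $a_{\leq\ell}=(a_1,\dots,a_\ell)$ and $a_{>\ell}=(a_{\ell+1},\dots,a_n)$. In unions, a list stands for the set of its entries.

\begin{lem}\label{lem:AF}
Let $\mu$ be strongly log-concave on $n$-subsets, $n\geq1$, and let $\xi,\zeta$ be probability measures on its support. There is a pair of random lists $a,b$ of length $n$ such that $a$ is a sample of $\xi$ in uniform order, $b$ is a sample of $\zeta$ in uniform order, the sets $a_{>\ell}\cup b_{\leq\ell}$ lie in the support of $\mu$, and
\[
F(\ell):=-S(a_{>\ell},b_{\leq\ell})-\E\log\mu(a_{>\ell}\cup b_{\leq\ell})
\]
satisfies $F(\ell)\leq(1-\frac\ell n)F(0)+\frac\ell nF(n)$ for $0\leq\ell\leq n$.
\end{lem}
\proof
Note that necessarily $F(0)=H(\xi|\mu)-\log n!$ and $F(n)=H(\zeta|\mu)-\log n!$.

\noindent\textbf{First exchange.} Let $q$ be the law of a uniformly chosen element of a sample of $\zeta$. Let $\mathcal C$ be the compact convex set of probability measures $\omega$ on the pairs $(R,j)$ with $|R|=n-1$ and $\mu(R\cup\{j\})>0$, whose first marginal is $\xi D$. Put
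\[
G(\omega)=\log n+\sum_{R,j}\omega(R,j)\log\frac{\omega(R,j)}{\mu(R\cup\{j\})}.
\]
Fix $\psi\in\R^E$, and let $\gamma=\int e^{\psi(x)}d\mu(x)$ and $\mu^\psi=e^{\psi}\mu/\gamma$. Then
\[
\mu^\psi D(R)=\frac{e^{\psi(R)}}{n\gamma}\sum_{j\notin R}\mu(R\cup\{j\})e^{\psi_j}.
\]
We apply \eqref{eq:dual} for each $R$, then Lemma \ref{lem:CGM} to $\mu^\psi$, then \eqref{eq:dual} once more:
\begin{align*}
\min_{\omega\in\mathcal C}\Big\{G(\omega)-\int\psi_j\,d\omega\Big\}
&=H(\xi D|\mu^\psi D)+\Big(1-\frac1n\Big)\int\psi(x)\,d\xi(x)-\log\gamma\\
&\leq\Big(1-\frac1n\Big)H(\xi|\mu)-\frac1n\log\gamma\\
&\leq\Big(1-\frac1n\Big)H(\xi|\mu)+\frac1nH(\zeta|\mu)-\sum_jq_j\psi_j.
\end{align*}
The function $G(\omega)-\int\psi_j\,d\omega+\sum_jq_j\psi_j$ is convex and continuous in $\omega$ and affine in $\psi$. By the minimax theorem there is $\omega\in\mathcal C$ for which it is at most $(1-\frac1n)H(\xi|\mu)+\frac1nH(\zeta|\mu)$ for all $\psi$. Such an $\omega$ has second marginal $q$, and
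\begin{equation}\label{eq:first}
G(\omega)-\log n!\leq\Big(1-\frac1n\Big)F(0)+\frac1nF(n).
\end{equation}

\noindent\textbf{Induction.} The case $n=1$ is trivial. For $n\geq2$, draw $(R,b_1)$ according to $\omega$. Given $b_1=j$, apply the lemma in the link of $\{j\}$ to two measures: the conditional law of $R$, and the law of $y\sm\{j\}$ under $\zeta(\,\cdot\,|j\in y)$. This produces $a_{>1}$ and $b_{>1}$, where $a_{>1}$ lists $R$. Finally draw $a_1$ so that $R\cup\{a_1\}$ has law $\xi$ and $a_1$ is a uniform element of it, independently of everything else given $R$. The lists $a$ and $b$ have the required laws, and $F(1)=G(\omega)-\log n!$. Averaging the induction hypothesis over $j$ and subtracting $S(b_1)$ from both sides gives
\[
F(\ell)\leq\frac{n-\ell}{n-1}F(1)+\frac{\ell-1}{n-1}F(n),\qquad1\leq\ell\leq n.
\]
Together with \eqref{eq:first}, this is the claim.
\endproof

From now on $\mu$ is a strongly log-concave probability measure on $r$-subsets, unless otherwise stated. Given $\nu_0,\nu_1\in\Pc(\B)$, we write $H_0=H(\nu_0|\mu)$ and $H_1=H(\nu_1|\mu)$. A \emph{plan} from $\nu_0$ to $\nu_1$ is a random triple $(X,T,Y)$ with $X\sim\nu_0$, $Y\sim\nu_1$ and $T\subset X\cap Y$. Its \emph{length} is $N=r-|T|\geq d(X,Y)$.

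\begin{prop}\label{prop:interp}
Any plan can be modified, without changing the laws of $(X,T)$ and $(Y,T)$, so as to carry lists $a$ of $X\sm T$ and $b$ of $Y\sm T$ with the following properties.
\begin{itemize}
\item[$(i)$] The order of $a$ is uniform given $(X,T)$, and that of $b$ is uniform given $(Y,T)$.
\item[$(ii)$] $Z_\ell:=T\cup a_{>\ell}\cup b_{\leq\ell}$ belongs to $\B$ for $0\leq\ell\leq N$.
\item[$(iii)$] If $L\in\{0,\dots,N\}$ is independent of $(a,b)$ given $T$, and $\E[L|T]=tN$, then
\begin{multline}\label{eq:star}
-S(T)-S(a_{>L},b_{\leq L}|T,L)-\E\log\mu(Z_L)\\
\leq(1-t)\big(H_0-S(a|X)\big)+t\big(H_1-S(b|Y)\big).
\end{multline}
\end{itemize}
\end{prop}
\proof
For each value of $T$ with $N\geq1$, apply Lemma \ref{lem:AF} in the link of $T$ to the conditional laws of $X\sm T$ and $Y\sm T$, and call $F_T$ the resulting function. If $N=0$ set $F_T(0)=-\log\mu(T)$. Then $\E F_T(L)\leq(1-t)\E F_T(0)+t\,\E F_T(N)$. Subtract $S(T)$ from both sides, and use $S(T,a)=S(X)+S(a|X)$ and $S(T,b)=S(Y)+S(b|Y)$.
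\endproof

\section{Pr\'ekopa-Leindler inequality on matroids}\label{Sec2}
\subsection{From displacement convexity to the Pr\'ekopa-Leindler Inequality}
A coupling $(X,Y)$ is called \emph{$p$-optimal} if it minimizes $\|d(X,Y)\|_{L^p}$ among all couplings with the same marginals. The entropic form of Theorem \ref{thm:PL} is the following.

\begin{thm}[displacement convexity of entropy]\label{thm:entropic}
Let $\nu_0,\nu_1\in\Pc(\B)$ and $p\in[1,\infty]$. There is a random geodesic $Z_0,\dots,Z_N$, whose endpoints form a $p$-optimal coupling of $\nu_0$ and $\nu_1$, such that the measures $\nu_{t,u}=\Law(Z_{\lfloor tN+u\rfloor})$ satisfy
\begin{equation}\label{eq:entropic}
\int_0^1H(\nu_{t,u}|\mu)\,du\leq(1-t)H(\nu_0|\mu)+tH(\nu_1|\mu)-\frac1r\,\E\,c_t(N),\qquad\forall t\in(0,1).
\end{equation}
\end{thm}

By convexity, the left hand side is at least $H(\nu_t|\mu)$, where $\nu_t=\int_0^1\nu_{t,u}\,du$. For $t=1/2$ it is the average of the entropies of the lower and upper midpoints, as in the theorem of \cite{GRST} on $\Z$.

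\proof[Proof of Theorem \ref{thm:PL}]
We may assume that $f$ and $g$ have positive integrals. Take $\nu_0$ and $\nu_1$ proportional to $f\mu$ and $g\mu$, so that
\[
\log\int f\,d\mu=\E\log f(Z_0)-H_0,\qquad\log\int g\,d\mu=\E\log g(Z_N)-H_1.
\]
By \eqref{eq:dual}, $\log\int h\,d\mu\geq\E\log h(Z_{\lfloor tN+u\rfloor})-H(\nu_{t,u}|\mu)$ for each $u$. Integrate in $u$, and note that
\[
\int_0^1\log h(z_{\lfloor tn+u\rfloor})\,du=(1-\theta)\log h(z_{\lfloor tn\rfloor})+\theta\log h(z_{\lceil tn\rceil}).
\]
Item $(i)$ then follows from its hypothesis and \eqref{eq:entropic}. For Item $(ii)$, take $t=1/2$ and apply \eqref{eq:dual} to $h$ when $u<1/2$ and to $k$ when $u\geq1/2$.
\endproof

\subsection{Proof of the displacement convexity}
The curvature term comes from the fact that an element cannot be removed twice.

\begin{lem}\label{lem:prefix}
Let $a$ be a random subset of a fixed set of cardinality $r$, listed in uniform order, and let $N$ be its length. Let $U$ be independent of $a$ and uniform on $[0,1)$, and put $L=\lfloor tN+U\rfloor$. Then
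\[
S(a_{\leq L}|U)\geq tS(a)+\frac{\E\,c_t(N)}{2r},\qquad S(a_{>L}|U)\geq(1-t)S(a)+\frac{\E\,c_t(N)}{2r}.
\]
\end{lem}
\proof
We have $S(a)=S(N)+S(a|N)$ and $S(a_{\leq L}|U)\geq S(L|U)+S(a_{\leq L}|N,U)$. We compare these term by term.

Knowing $N$ amounts to knowing the variables $\1_{N\geq k}$, $1\leq k\leq r$. Given $U$, knowing $L$ amounts to knowing those with $k$ in $J=\{k:\lfloor tk+U\rfloor>\lfloor t(k-1)+U\rfloor\}$. Since $\P(k\in J)=t$, Shearer's inequality gives $S(L|U)\geq tS(N)$.

Now condition on $N=n\geq1$, and let $s_k$ be the entropy of $a_{\leq k}$. For $0<k<n$, exchangeability shows that $2s_k-s_{k-1}-s_{k+1}$ is the mutual information of $a_k$ and $a_{k+1}$ given $a_{\leq k-1}$. These two variables have the same conditional law $q$ and are never equal. So the relative entropy of their joint law with respect to $q\otimes q$ is at least $-\log(1-\sum_iq_i^2)\geq1/r$. Hence $s_k+k^2/(2r)$ is concave in $k$, and
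\[
s_\ell\geq\frac\ell n\,s_n+\frac{\ell(n-\ell)}{2r}.
\]
Since $\E[L|N]=tN$ and $\E[L(N-L)|N]=c_t(N)$, the first inequality follows. The second is proved in the same way, with $N-L$ and the complement of $J$.
\endproof

\proof[Proof of Theorem \ref{thm:entropic}]
Assume first that $1<p<\infty$. Among the plans minimizing $\E N^p$, choose one maximizing
\[
\Sigma=S(T|X)+S(T|Y)+2\,\E\log N!.
\]
Both quantities depend only on the laws of $(X,T)$ and $(Y,T)$, so we may assume that the plan is as in Proposition \ref{prop:interp}. The minimal value of $\E N^p$ is the minimum of $\E\,d^p$ over all couplings. Therefore $(X,Y)$ is $p$-optimal, $N=d(X,Y)$ almost surely, and $Z_0,\dots,Z_N$ is a geodesic. Also $\Sigma=S(a|X)+S(b|Y)$.

Fix $t$ and $u\in[0,1)$. Put $L=\lfloor tN+u\rfloor$, $M=N-L$ and $Z=Z_L$. We claim that
\begin{equation}\label{eq:labels}
S(a_{>L},b_{\leq L}|Z)\leq\Sigma-S(a_{\leq L}|X)-S(b_{>L}|Y).
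\end{equation}
Take a second copy of the whole construction, marked with primes, which has the same value of $Z$ and is independent of the first given $Z$.

\noindent\textbf{The coupling $(X,Y')$ is optimal.} Both $L$ and $M$ are non-decreasing functions of $N$, so $(L-L')(M-M')\geq0$. By strict convexity,
\[
(L+M')^p+(L'+M)^p\leq(L+M)^p+(L'+M')^p,
\]
with equality only if $L=L'$ or $M=M'$. By symmetry between the two copies, and since $d(X,Y')\leq d(X,Z)+d(Z,Y')$, we get
\[
\E\,d(X,Y')^p\leq\E(L+M')^p\leq\E N^p.
\]
As $(X,Y')$ is a coupling of $\nu_0$ and $\nu_1$, both inequalities are equalities. Thus, almost surely, $d(X,Y')=L+M'$, and either $L=L'$ or $M=M'$. In both cases
\begin{equation}\label{eq:split}
L=\lfloor t(L+M')+u\rfloor.
\end{equation}

\noindent\textbf{The entropy of the new plan.} We have $X\sm Y'\subset(X\sm Z)\cup(Z\sm Y')$ and $|X\sm Y'|=L+M'$. So the concatenation $\tilde a=(a_{\leq L},a'_{>L'})$ lists $X\sm Y'$. Likewise $\tilde b=(b_{\leq L},b'_{>L'})$ lists $Y'\sm X$. The plan $(X,X\cap Y',Y')$ minimizes $\E N^p$, and an ordering of $n$ elements has entropy at most $\log n!$. By the choice of our plan,
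\[
S(\tilde a|X)+S(\tilde b|Y')\leq\Sigma.
\]
By \eqref{eq:split}, each concatenation determines its two pieces. Using the conditional independence of the copies,
\[
S(\tilde a|X)=S(a_{\leq L}|X)+S(a'_{>L'}|X,a_{\leq L})\geq S(a_{\leq L}|X)+S(a_{>L}|Z).
\]
In the same way $S(\tilde b|Y')\geq S(b_{>L}|Y)+S(b_{\leq L}|Z)$. Since $S(a_{>L},b_{\leq L}|Z)\leq S(a_{>L}|Z)+S(b_{\leq L}|Z)$, this proves \eqref{eq:labels}.

\noindent\textbf{Conclusion.} The triples $(T,a_{>L},b_{\leq L})$ and $(Z,a_{>L},b_{\leq L})$ determine each other, so
\[
H(\nu_{t,u}|\mu)=-S(T)-S(a_{>L},b_{\leq L}|T)-\E\log\mu(Z)+S(a_{>L},b_{\leq L}|Z).
\]
Replace $u$ by an independent uniform variable $U$ and average. By \eqref{eq:star} and \eqref{eq:labels},
\begin{multline*}
\int_0^1H(\nu_{t,u}|\mu)\,du\leq(1-t)H_0+tH_1\\
-\big[S(a_{\leq L}|X,U)-tS(a|X)\big]-\big[S(b_{>L}|Y,U)-(1-t)S(b|Y)\big].
\end{multline*}
By Lemma \ref{lem:prefix}, applied conditionally on $X$ and on $Y$, each bracket is at least $\E\,c_t(N)/(2r)$. This gives \eqref{eq:entropic}.

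The cases $p=1$ and $p=\infty$ follow by taking limits. Indeed the laws of random geodesics form a compact set, on which both sides of \eqref{eq:entropic} are continuous. For $p\to\infty$, note that if some coupling satisfies $d\leq n$, then a $p$-optimal one has $\P(N>n)\leq(n/(n+1))^p$.
\endproof

\section{Inequalities with dimension-free curvature terms}\label{Sec3}
\subsection{Displacement convexity at positive temperature}
The \emph{$s$-thinning} of a set is obtained by keeping each element independently with probability $s$. Let $\ep\in(0,1)$, and let $\beta_\ep^x$ be the law of the $\ep$-thinning of $x$. For random sets $C\subset X$ with $|X|=r$, define
\begin{equation}\label{eq:J}
\begin{aligned}
J_\ep(C|X)&=\E\,H\big(\Law(C|X)\,\big|\,\beta_\ep^X\big)\\
&=-S(C|X)-\E|C|\log\ep-(r-\E|C|)\log(1-\ep).
\end{aligned}
\end{equation}
The \emph{$\ep$-cost} of a plan is $J_\ep(X\sm T|X)+J_\ep(Y\sm T|Y)$. For $t\in(0,1)$ put
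\[
\ep_t=1-(1-\ep)^t,\qquad\sigma_t=\ep_t/\ep\in[t,1],
\]
and
\[
\Delta^\ep_t(C|X)=tJ_\ep(C|X)-J_{\ep_t}(C'|X),
\]
where $C'$ is the $\sigma_t$-thinning of $C$.

\begin{lem}\label{lem:thin}
$\Delta^\ep_t(C|X)\geq0$.
\end{lem}
\proof
We may fix $X=x$ and, by continuity, assume that $t=k/n$. Consider an array with rows indexed by $x$ and $n$ columns, whose cells are marked independently with probability $\ep_{1/n}$. The set of rows containing a mark has law $\beta_\ep^x$. Reweight the law of the array by a function of this set, so that the set gets the law of $C$. The relative entropy of the new law is $J_\ep(C|X)$, and the columns are still exchangeable. By Shearer's inequality, the relative entropy of the first $k$ columns is at most $tJ_\ep(C|X)$. The set of rows with a mark in these columns has law $\beta^x_{\ep_t}$ before the reweighting and the law of $C'$ after it. The data processing inequality concludes.
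\endproof

\begin{prop}\label{prop:temp}
Consider a plan from $\nu_0$ to $\nu_1$ of minimal $\ep$-cost, as in Proposition \ref{prop:interp}. Let $t\in(0,1)$. Given the plan and its lists, let $L$ be binomial with parameters $N$ and $t$. Then
\begin{equation}\label{eq:temp}
H(\Law(Z_L)|\mu)\leq(1-t)H_0+tH_1-\Delta_t^\ep(X\sm T|X)-\Delta_{1-t}^\ep(Y\sm T|Y).
\end{equation}
\end{prop}
\proof
Write $J_X$ and $J_Y$ for the two terms of the cost. Let $V$ and $W$ be the sets listed by $a_{>L}$ and $b_{\leq L}$, so that $Z=Z_L$ is the disjoint union of $T$, $V$ and $W$. We have
\[
S(a_{>L},b_{\leq L}|T,L)\leq S(V,W|T)-S(L|T)+\E\log\big(L!(N-L)!\big)
\]
and $S(L|T)=\eta(t)\E N-\E\log\binom NL$. Hence \eqref{eq:star} gives
\[
-S(T,V,W)+\eta(t)\E N-\E\log\mu(Z)\leq(1-t)\big(H_0-S(T|X)\big)+t\big(H_1-S(T|Y)\big).
\]
Call \emph{reference labelling} of $Z$ the one which puts its elements independently in $T$, $V$, $W$ with probabilities $1-\ep$, $(1-t)\ep$, $t\ep$. Let $J_Z$ be the mean relative entropy of the actual labelling, given $Z$, with respect to it:
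\[
J_Z=-S(V,W|Z)+\eta(t)\E N-\E N\log\ep-(r-\E N)\log(1-\ep).
\]
By \eqref{eq:J}, the preceding inequality reads
\begin{equation}\label{eq:AFtemp}
H(\Law(Z)|\mu)+J_Z\leq(1-t)(H_0+J_X)+t(H_1+J_Y).
\end{equation}

We now bound $J_Z$ from below. Let $T_0$ be the union of $T$ and of a $\frac{1-\sigma_t}{1-t}$-thinning of $V$. Let $T_1$ be the union of $T$ and of an independent $\frac{1-\sigma_{1-t}}{t}$-thinning of $W$. Then $T_0\subset X\cap Z$ and $T_1\subset Y\cap Z$. By Proposition \ref{prop:interp}$(i)$, given $(X,T)$ the set $V$ is a $(1-t)$-thinning of $X\sm T$. So $X\sm T_0$ is a $\sigma_t$-thinning of $X\sm T$. Similarly, given $(Y,T)$, the set $Y\sm T_1$ is a $\sigma_{1-t}$-thinning of $Y\sm T$.

Apply the same construction to the reference labelling. An element then lies in $T_0$ with probability $(1-\ep)^t$, in $T_1$ with probability $(1-\ep)^{1-t}$, and in both with probability $1-\ep$. So under the reference labelling $T_0$ and $T_1$ are independent. By data processing and the superadditivity of relative entropy with respect to a product measure,
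\begin{equation}\label{eq:super}
J_{\ep_t}(Z\sm T_0|Z)+J_{\ep_{1-t}}(Z\sm T_1|Z)\leq J_Z.
\end{equation}

Let $(Y',T_1')$ be a copy of $(Y,T_1)$ given $Z$, conditionally independent of $(X,T_0)$, and let $\tilde T=T_0\cap T_1'$. Then $(X,\tilde T,Y')$ is a plan, and we claim that
\begin{equation}\label{eq:chain}
J_\ep(X\sm\tilde T|X)\leq J_{\ep_t}(X\sm T_0|X)+J_{\ep_{1-t}}(Z\sm T_1|Z).
\end{equation}
Indeed, deleting elements with probability $\ep_t$, and then deleting the remaining ones with probability $\ep_{1-t}$, amounts to deleting them with probability $\ep$. By data processing and the chain rule, the left hand side of \eqref{eq:chain} is at most
\[
J_{\ep_t}(X\sm T_0|X)+\E\,H\big(\Law(T_0\sm\tilde T|X,T_0)\,\big|\,\beta^{T_0}_{\ep_{1-t}}\big).
\]
By convexity, the last term can only increase if we also condition on $Z$. Since $T_0\sm\tilde T$ is the trace of $Z\sm T_1'$ on $T_0$, it is then at most $J_{\ep_{1-t}}(Z\sm T_1|Z)$. This proves \eqref{eq:chain}.

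Add to \eqref{eq:chain} the symmetric bound for $Y'$, and use \eqref{eq:super} and the minimality of the cost:
\[
J_X+J_Y\leq J_{\ep_t}(X\sm T_0|X)+J_{\ep_{1-t}}(Y\sm T_1|Y)+J_Z.
\]
Inserting this bound on $J_Z$ into \eqref{eq:AFtemp} gives \eqref{eq:temp}.
\endproof

\subsection{From log-concavity to displacement convexity, and back}
\proof[Proof of Theorem \ref{thm:Borell}, $(i)\Rightarrow(ii)$]
Let $\ep\to0$ along a sequence for which the laws of the variables $(X,T,Y,a,b)$ of Proposition \ref{prop:temp} converge. By \eqref{eq:J}, the $\ep$-cost of a plan is $2\,\E N\log(1/\ep)+O(1)$, uniformly in the plan. So the limit plan minimizes $\E N$, and in particular $T=X\cap Y$. Its lists are uniformly ordered. Hence $Z=Z_L$ satisfies $X\cap Y\subset Z\subset X\cup Y$ and \eqref{eq:mean}.

Let $C=X\sm T$ and let $C_t$ be its $t$-thinning. Since $\sigma_t=t+O(\ep)$, formula \eqref{eq:J} shows that $\Delta^\ep_t(C|X)$ converges to
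\[
\Delta=S(C_t|X)-tS(C|X)+(t\log t)\,\E|C|,
\]
computed for the limit plan. Condition on $X=x$ and put $u_i=\P(i\notin Y|X=x)$ for $i\in x$. Write $C_t=C\cap J$, where $J$ is an independent $t$-thinning of $x$. We compare $C$ and $C_t$ with the product measures having the same marginals. Convexity of relative entropy and Shearer's inequality give
\[
\sum_{i\in x}\eta(tu_i)-S(C_t|X=x)\leq t\Big(\sum_{i\in x}\eta(u_i)-S(C|X=x)\Big).
\]
As $\eta(tu)-t\eta(u)+tu\log t=\alpha_t(u)$, this means that $\Delta\geq\E\sum_{i\in X}\alpha_t(\P(i\notin Y|X))$. The same holds for $Y$, with $1-t$ in place of $t$. So \eqref{eq:temp} yields \eqref{eq:weak} in the limit.
\endproof

\proof[Proof of Theorem \ref{thm:Borell}, $(ii)\Rightarrow(i)$]
Here $\mu$ is only assumed to satisfy $(ii)$. Let $v,w\in(0,\infty)^E$ and $z=(1-t)v+tw$. Apply $(ii)$ to the tilts
\[
\nu_0(x)=\frac{\mu(x)\prod_{i\in x}v_i}{g_\mu(v)},\qquad\nu_1(x)=\frac{\mu(x)\prod_{i\in x}w_i}{g_\mu(w)}.
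\]
Put $p_i=\P(i\in X)$, $q_i=\P(i\in Y)$ and $m_i=(1-t)p_i+tq_i$. We discard the elements that belong to no set of $\B$, so these numbers are positive. Then
\[
H_0=\sum_ip_i\log v_i-\log g_\mu(v),\qquad H_1=\sum_iq_i\log w_i-\log g_\mu(w).
\]
By \eqref{eq:dual} and \eqref{eq:mean}, $H(\Law(Z)|\mu)\geq\sum_im_i\log z_i-\log g_\mu(z)$.

If $p_i\geq q_i$, then $\P(i\notin Y|i\in X)\geq1-q_i/p_i$. By Jensen's inequality, the contribution of $i$ to the two curvature terms of \eqref{eq:weak} is at least
\[
p_i\,\alpha_t\Big(1-\frac{q_i}{p_i}\Big)=(1-t)p_i\log\frac{p_i}{m_i}+tq_i\log\frac{q_i}{m_i}.
\]
By symmetry, the right hand side is also a lower bound when $p_i\leq q_i$. Therefore
\begin{multline*}
\log g_\mu(z)-(1-t)\log g_\mu(v)-t\log g_\mu(w)\\
\geq\sum_i\Big[(1-t)p_i\log\frac{p_i}{v_i}+tq_i\log\frac{q_i}{w_i}-m_i\log\frac{m_i}{z_i}\Big].
\end{multline*}
Each bracket is non-negative, because $(p,v)\mapsto p\log(p/v)$ is convex.
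\endproof

\subsection{From displacement convexity to Talagrand's inequality}
For a non-empty $A\subset\B$, define the convex distance
\[
d_c(x,A)=\max\Big\{\min_{y\in A}\sum_{i\in x\sm y}w_i\ :\ w\in[0,\infty)^x,\ \sum_{i\in x}w_i^2\leq1\Big\}.
\]
Only the elements of $x$ receive weights. On a product space this is the distance of \cite{Tal95}.

\begin{cor}\label{cor:Tal}
For every strongly log-concave $\mu$ and every non-empty $A\subset\B$,
\[
\int e^{d_c(x,A)^2/4}\,d\mu(x)\leq\frac1{\mu(A)}.
\]
\end{cor}
\proof
Take $t=1/2$ and $\nu_1=\mu(\,\cdot\,|A)$ in \eqref{eq:weak}. By the Cauchy-Schwarz inequality, $d_c(X,A)^2\leq\sum_{i\in X}\P(i\notin Y|X)^2$. The left hand side of \eqref{eq:weak} is non-negative and $\alpha_{1/2}(u)\geq u^2/8$. Hence $\frac14\int d_c(x,A)^2\,d\nu_0-H_0\leq-\log\mu(A)$ for all $\nu_0$, and \eqref{eq:dual} concludes.
\endproof

With a worse constant, a bound of this type is within reach of the entropy method \cite{BLM} combined with \cite{CGM}. The constant $1/4$ obtained here is Talagrand's.

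\section{Isoperimetric inequalities}\label{Sec4}
Both parts of Theorem \ref{thm:iso} follow the same scheme. We find a transport which halves the entropy while moving every point by a controlled amount. By convexity the entropy must already decrease at the start of the motion, and this forces mass across the boundary. The scheme is a transport analogue of Ledoux's semigroup proof \cite{Led} of Buser's inequality.

\subsection{From displacement convexity to Harper's inequality}
\proof[Proof of \eqref{eq:Harper}]
Let $\nu_0=\mu(\,\cdot\,|A)$, so that $H_0=\log(1/\mu(A))\geq\log2$. Apply \eqref{eq:weak} to $\nu_0$ and $\mu$. By the Cauchy-Schwarz inequality,
\[
\big(\E\,d(X,Y)\big)^2\leq r\,\E\sum_{i\in X}\P(i\notin Y|X)^2\leq2rH_0/t.
\]
Letting $t\to1$, we obtain a coupling $(X,Y)$ of $\nu_0$ and $\mu$ with $\E\,d(X,Y)\leq\sqrt{2rH_0}$. Put $n=\lfloor20\sqrt{2rH_0}\rfloor\geq2$, so that $\delta=\P(d(X,Y)>n)\leq1/20$.

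Let $\nu_1$ be the law of the variable equal to $Y$ if $d(X,Y)\leq n$ and to $X$ otherwise. It is a mixture, with weights $1-\delta$ and $\delta$, of two measures whose densities are at most $1/(1-\delta)$ and $1/(\delta\mu(A))$. Hence
\[
H_1\leq\eta(\delta)+\delta H_0\leq\frac15+\frac{H_0}{20}\leq\frac{H_0}2.
\]
Apply Theorem \ref{thm:entropic} with $p=\infty$ and $t=1/n$. Since $N\leq n$, every $\nu_{t,u}$ with $u<1$ is supported on $A^+$. So $-\log\mu(A^+)\leq H_0-H_0/(2n)$, and
\[
\frac{\mu(A^+)}{\mu(A)}\geq1+\frac{H_0}{2n}\geq1+\frac1{60}\sqrt{\frac{H_0}r}.
\]
\endproof

\subsection{From displacement convexity to Margulis' inequality}
To remove the dependence on $r$, we measure displacements by the $\ep$-cost. The first lemma is a transport-entropy inequality of the kind introduced by Conforti \cite{Con} for diffusions.

\begin{lem}\label{lem:cost}
For every $\nu_0\in\Pc(\B)$ there is a plan from $\nu_0$ to $\mu$ of $\ep$-cost at most $2H_0/\ep$.
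\end{lem}
\proof
Consider the following Markov process on $\B$. Each of the $r$ elements carries a Poisson clock of rate $1$. When a clock rings, its element is resampled according to $\mu$ conditioned on the other $r-1$, and the new element inherits the clock. The process is reversible for $\mu$. Let $(P_s)$ be its semigroup and $\mathcal E$ its Dirichlet form. For $\nu=f\mu$, Lemma \ref{lem:CGM} and Jensen's inequality give the modified logarithmic Sobolev inequality of \cite{CGM}:
\[
H(\nu|\mu)\leq r\big(H(\nu|\mu)-H(\nu D|\mu D)\big)\leq\mathcal E(f,\log f).
\]
Mossel, Oleszkiewicz and Sen \cite{MOS} proved that any reversible semigroup satisfying $H(f\mu|\mu)\leq\mathcal E(f,\log f)$ for all densities $f$ is reverse hypercontractive. In particular, for every function $\varphi$ and $s>0$,
\begin{equation}\label{eq:MOS}
\int(P_se^\varphi)^{-q}\,d\mu\leq\exp\Big(-q\int\varphi\,d\mu\Big),\qquad q=e^s-1.
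\end{equation}

Choose $s$ with $e^{-s}=1-\ep$, so that $1+1/q=1/\ep$. Let $\Pi$ be the law of $(X,T,Y)$, where $X$ and $Y$ are the states of the stationary process at times $0$ and $s$, and $T$ is the set of elements whose clocks have not rung. Under $\Pi$, the law of $X\sm T$ given $X$ is $\beta_\ep^X$. By reversibility, the law of $Y\sm T$ given $Y$ is $\beta_\ep^Y$. Let $Q$ range over the laws on the support of $\Pi$ under which $X\sim\nu_0$. By \eqref{eq:dual}, used twice, and \eqref{eq:MOS},
\[
\min_Q\big\{H(Q|\Pi)-\E_Q\varphi(Y)\big\}=H_0-\int\log P_se^\varphi\,d\nu_0\leq H_0+\frac{H_0}q-\int\varphi\,d\mu.
\]
As in Lemma \ref{lem:AF}, the minimax theorem provides $Q$ such that $Y\sim\mu$ and $H(Q|\Pi)\leq H_0/\ep$. By the chain rule, each of the two terms of its $\ep$-cost is at most $H(Q|\Pi)$.
\endproof

We need a bound on the cost at every point, and not only on average. We get it from one step of a minimizing movement scheme, in the manner of \cite{JKO}, and a maximum principle.

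\begin{lem}\label{lem:JKO}
Let $\nu_0=\rho_0\mu\in\Pc(\B)$ with $\max\rho_0\leq2\min\rho_0$, and let $\lambda=4/\ep$. There are $\nu_1\in\Pc(\B)$ with $H_1\leq H_0/2$ and a plan from $\nu_0$ to $\nu_1$ of minimal $\ep$-cost such that
\[
\Law(X\sm T|X=x)\leq2^\lambda\beta_\ep^x,\qquad\forall x\in\B.
\]
\end{lem}
\proof
Minimize the sum of $\lambda H_1$ and the $\ep$-cost, over all $\nu_1=\rho_1\mu$ and all plans from $\nu_0$ to $\nu_1$. By Lemma \ref{lem:cost} the minimum is at most $2H_0/\ep$, so $H_1\leq H_0/2$.

The variables of this problem are the laws $\pi_0(x,T)$ of $(X,T)$ and $\pi_1(y,T)$ of $(Y,T)$. They are subject to the linear constraints
\[
\sum_T\pi_0(x,T)=\nu_0(x),\qquad\sum_x\pi_0(x,T)=\sum_y\pi_1(y,T).
\]
Up to an affine term, the objective is $-S(X,T)-S(Y,T)-(\lambda-1)S(Y)$. Some admissible pair charges every $(x,T)$ with $T\subset x\in\B$, as one sees by taking $Y=X$. Since $u\log u$ has slope $-\infty$ at $0$, the minimizer charges all of them too.

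Put $K(x,T)=\ep^{r-|T|}(1-\ep)^{|T|}\1_{T\subset x}$ and $Kw(x)=\sum_TK(x,T)w(T)$. The Lagrange conditions provide a positive function $w$, defined on the subsets of the elements of $\B$, such that
\[
\pi_0(x,T)=\nu_0(x)K(x,T)\frac{w(T)}{Kw(x)},\qquad\pi_1(y,T)=\nu_1(y)K(y,T)\frac{\rho_1(y)^{-\lambda}}{w(T)}.
\]
Summing the second identity over $T$ gives $\rho_1^\lambda=K(1/w)$. The equality of the two laws of $T$ now reads
\[
w(T)^2\sum_{x\supset T}\mu(x)\frac{\rho_0(x)}{Kw(x)}=\sum_{y\supset T}\mu(y)\big(K(1/w)(y)\big)^{1/\lambda-1}.
\]
Let $w_+$ and $w_-$ be the maximum and the minimum of $w$. Since $1/\lambda-1<0$, evaluating this identity at the points where they are attained gives
\[
w_+\min\rho_0\leq w_+^{1-1/\lambda},\qquad w_-\max\rho_0\geq w_-^{1-1/\lambda}.
\]
Hence $w_+/w_-\leq2^\lambda$, and $w(T)/Kw(x)\leq2^\lambda$.
\endproof

\proof[Proof of \eqref{eq:Margulis}]
We may assume that $v=\mu(A)\in(0,1)$. Let $\rho_0=(1+\1_A)/(1+v)$. Since $u\log u$ has second derivative $1/u$,
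\[
H_0\geq\frac{\operatorname{Var}_\mu(\rho_0)}{2\max\rho_0}=\frac{v(1-v)}{4(1+v)}.
\]
Fix $\ep\in(0,1)$ and apply Proposition \ref{prop:temp} and Lemma \ref{lem:thin} to the plan of Lemma \ref{lem:JKO}. Together with \eqref{eq:dual} they give
\[
\E\log\rho_0(Z_L)\leq H(\Law(Z_L)|\mu)\leq H_0-tH_0/2.
\]
Since $H_0=\E\log\rho_0(X)$, it follows that $tH_0/2\leq(\log2)\,\P(X\in A,\ Z_L\notin A)$.

Let $I$ be the number of elements of $X\sm T$ that are pivotal at $X$, with $I=0$ if $X\notin A$. If $X\in A$, $L=1$ and $Z_1\notin A$, then $a_1$ is pivotal. Since $a_1$ is uniform in $X\sm T$,
\[
\P(X\in A,\ Z_L\notin A)\leq t\,\E I+O(t^2).
\]
The plan does not depend on $t$, so letting $t\to0$ yields $H_0/2\leq(\log2)\,\E I$.

We have $I=0$ unless $X\in\partial A$. For $x\in\partial A$, the mean of $2^I$ under $\beta_\ep^x$ is $(1+\ep)^{s_A(x)}$. So, by \eqref{eq:dual} and Lemma \ref{lem:JKO},
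\[
(\log2)\,\E[I|X=x]\leq\lambda\log2+s_A(x)\log(1+\ep)\leq\frac3\ep+\ep\,s_A(x).
\]
Since $\rho_0=2/(1+v)$ on $A$, we conclude that
\[
\frac{v(1-v)}{16}\leq\frac3\ep\,\mu(\partial A)+\ep\int s_A\,d\mu.
\]
By continuity this also holds for $\ep=1$. The choice $\ep^2=\mu(\partial A)/\int s_A\,d\mu$ gives \eqref{eq:Margulis}, and completes the proof of Theorem \ref{thm:iso}.
\endproof

\end{document}
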